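\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\lc}{\mathrm{lc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\into}{\mathbin{\lrcorner}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{De Giorgi's theorem for differential forms:\\ the exact range of validity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine when $k$-forms solving $d^*(a(x)|du|^{p-2}du)=0$ in the Coulomb gauge are H\"older continuous for every measurable scalar weight $a$ bounded between positive constants. In dimension $n$ this happens if and only if $k\in\{0,n-1\}$, or $k=n-2$ and $p\ge2$, or $p\ge n$. In particular, a question of Giaquinta and Hong has a negative answer in every dimension $n\ge4$. In all the remaining cases, a weight with only two values admits a solution that is unbounded on every ball. We also find the optimal Morrey exponent of $du$ for all $n$, $k$ and $p$.
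\end{abstract}

\section{Introduction}

Let $\Omega\subset\R^n$ be open, $n\ge2$, and let $0\le k\le n-1$ and $1<p<\infty$. We study real-valued $k$-forms $u$ that solve
\begin{equation}\label{eq:u}
d^*\bigl(a(x)|du|^{p-2}du\bigr)=0,\qquad d^*u=0\qquad\text{in }\Omega .
\end{equation}
The second equation is the Coulomb gauge. The weight is a scalar function, and we assume only that
\begin{equation}\label{eq:a}
a\ \text{is measurable},\qquad 0<a^-\le a(x)\le a^+<\infty .
\end{equation}

For $k=0$ all solutions are H\"older continuous, by the theorem of De Giorgi \cite{DG57} and its extension to $p\ne2$. Giaquinta and Hong \cite{GH} asked whether the same holds for $k=1$ and $p=2$; see also the account in \cite[Section~1]{KK11}. Kang and Kim \cite{KK02} proved that it does for $n=3$; see also Yin \cite{Yin}. As far as we know, the question has remained open for every $n\ge4$. The classical singular solutions of elliptic systems \cite{DG68,Sou,JMS} do not decide it, because their coefficients are tensors fitted to the solution.

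We answer this question, together with its analogue for every degree and exponent. The first group of results concerns the field $\omega=du$, which solves
\begin{equation}\label{eq:om}
d^*\bigl(a(x)|\omega|^{p-2}\omega\bigr)=0,\qquad d\omega=0 .
\end{equation}
With $p'=p/(p-1)$, put
\begin{equation}\label{eq:lam}
\lambda_*=\begin{cases}
n-\min\{(k+1)p,\ (n-k-1)p'\}&\text{if }k\in\{0,n-2,n-1\},\\
0&\text{if }1\le k\le n-3 .
\end{cases}
\end{equation}
\begin{enumerate}
\item Every solution of \eqref{eq:om} belongs to the Morrey space $L^{p,\lambda_*}_\loc$.
\item If $k\le n-2$ and $\lambda>\lambda_*$, there are a two-valued weight and a solution that does not belong to $L^{p,\lambda}(B)$ for any ball $B$.
\end{enumerate}
These are Theorems~\ref{T:morrey} and \ref{T:main}. For the second-order system \eqref{eq:u} we obtain the following.
\begin{enumerate}
\item Solutions are H\"older continuous for all weights \eqref{eq:a} if and only if
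\begin{equation}\label{eq:good}
k\in\{0,n-1\},\qquad\text{or}\qquad k=n-2\ \text{ and }\ p\ge2,\qquad\text{or}\qquad p\ge n .
\end{equation}
\item If \eqref{eq:good} fails, some two-valued weight admits a solution that is unbounded on every ball.
\item If $1\le k\le n-3$, the classes $W^{1,p}$ and, for $p<n$, $L^{np/(n-p)}$ cannot be improved by an amount independent of $a^+/a^-$.
\end{enumerate}
See Theorems~\ref{T:holder} and \ref{T:int}. For $n=4$, $k=1$ and $p=2$ we also give a counterexample in closed form (Theorem~\ref{T:explicit}), which can be read independently of the rest. For $n=3$ and $k=1$, system \eqref{eq:u} is the stationary $p$-curl system
\[
\operatorname{curl}\bigl(a(x)|\operatorname{curl}\mathbf u|^{p-2}\operatorname{curl}\mathbf u\bigr)=0,\qquad \Div\mathbf u=0,
\]
and \eqref{eq:good} says that the theorem of Kang and Kim extends to $p\ge2$ and to no $p<2$.

There are two further consequences. Theorem~\ref{T:lame} settles, in all dimensions and degrees, the corresponding question for $d^*(a\,du)+d(b\,d^*u)=0$. It was suggested by Mitrea and answered for $n=3$ in \cite{KK11}. Corollary~\ref{C:px} shows that Alkhutov's H\"older estimate \cite{Alk} for the $p(x)$-Laplacian with a log-H\"older exponent does not extend to forms.

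For constant weights, $\omega$ itself is H\"older continuous by Uhlenbeck \cite{Uhl} and Hamburger \cite{Ham}. Balci, Sil and Surnachev \cite{BSS} treated variable weights and exponents. They proved a Meyers estimate for measurable $a$, and H\"older continuity of $u$ for continuous $a$ and vanishing log-H\"older exponents. We adopt their main device: one works with the gauge-invariant field $\omega$, and recovers a potential in the Coulomb gauge from a div-curl system when it is needed. This reduces our problem to the Morrey decay of $\omega$. It also removes the constraint $d^*u=0$ from the search for counterexamples. What remains is to find a closed form and a co-closed form that are positively proportional and have the right sizes. The weight is then read off from their ratio.

We find such pairs by convex integration. The Baire category scheme is a known one \cite{DM,Kir,DLS}. Irregular solutions of elliptic problems were built by convex integration in \cite{MS} and, for isotropic equations in the plane, in \cite{AFS}. The idea of prescribing both the field and the flux is used in \cite{Sou,JMS}, and \cite{JMS} contains nowhere continuous solutions for tensor coefficients. That fine isotropic mixtures can imitate anisotropic media is known from conductivity \cite{MaS} and elasticity \cite{MC}. The new ingredients are the computation of the lamination hull for forms (Propositions~\ref{P:open} and \ref{P:hull}) and a family of concentrating fields built from the contact form of the three-sphere (Proposition~\ref{P:conc}). The positive results follow from known methods, and we include their short proofs.

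Section~\ref{S:prel} fixes the notation. Section~\ref{S:plap} defines solutions and relates $\omega$ to its potentials. The main results are proved in Section~\ref{S:main} and transferred to second-order systems in Section~\ref{S:second}. The Appendix (Section~\ref{S:app}) states the results we quote and proves two elementary lemmas.

\section{Preliminaries}\label{S:prel}

\subsection{Notations}

Throughout, $m=k+1$ is the degree of $\omega$. We write $\Lambda^m=\Lambda^m(\R^n)$ and identify vectors with $1$-forms. Given an orthonormal basis $e^1,\dots,e^n$, the components of $\xi\in\Lambda^m$ are $\xi_I$, where $I$ runs over the family $\mathcal T$ of $m$-element subsets of $\{1,\dots,n\}$. A form is \emph{simple} if it is an exterior product of vectors. Our conventions are
\[
d=\sum_i e^i\wedge\partial_i,\qquad d^*=-\sum_i e^i\into\partial_i,\qquad dd^*+d^*d=-\Delta,\qquad \xi\wedge{*\eta}=\ip\xi\eta\,dV .
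\]

(\textit{Normal and tangential parts}) For a unit vector $\nu$ there is the orthogonal decomposition $\xi=\nu\wedge(\nu\into\xi)+\nu\into(\nu\wedge\xi)$. The first term is the normal part of $\xi$, and the second is its tangential part.

(\textit{Morrey spaces}) We write $\omega\in L^{p,\lambda}(O)$ if there is $N$ such that $\int_{B_r(x)}|\omega|^p\le Nr^\lambda$ for all balls $B_r(x)\subset O$. The space $L^{p,\lambda}_\loc(\Omega)$ is defined by requiring this for all open $O\Subset\Omega$.

(\textit{Perturbations}) Let $Z=\Lambda^m\times\Lambda^m$. A \emph{perturbation} in an open set $O$ is a map
\[
w=(d\varphi,d^*\psi):O\to Z,\qquad \varphi\in C_c^\infty(O;\Lambda^{m-1}),\quad \psi\in C_c^\infty(O;\Lambda^{m+1}).
\]
It has mean value zero, and we extend it by zero outside $O$. Translations and dilations of the independent variable take perturbations to perturbations.

\subsection{Lamination hulls}

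Let $1\le m\le n-1$. The wave cone of the constraints $d\omega=0$, $d^*\tau=0$ is
\[
\mathcal W=\{(\alpha,\beta)\in Z:\ \nu\wedge\alpha=0\ \text{and}\ \nu\into\beta=0\ \text{for some unit vector }\nu\}.
\]
It contains $(\zeta,0)$ and $(0,\zeta)$ for every simple $\zeta$. Since $\ip\alpha\beta=0$ on $\mathcal W$, the function $(\xi,\eta)\mapsto\ip\xi\eta$ is affine on every line whose direction lies in $\mathcal W$.

For $E\subset Z$ let $E^{(0)}=E$, and let $E^{(j+1)}$ be the union of the segments $[z_1,z_2]$ with $z_1,z_2\in E^{(j)}$ and $z_2-z_1\in\mathcal W$. The \emph{lamination hull} of $E$ is $E^\lc=\bigcup_jE^{(j)}$. The following properties are immediate by induction on $j$.
\begin{itemize}
\item $(E^\lc)^\lc=E^\lc$, and each point of $E^\lc$ lies in the hull of a finite subset of $E$.
\item The hull of an open set is open, and the hull of a connected set is connected.
\item Taking the hull commutes with the maps $(\xi,\eta)\mapsto(s\xi,t\eta)$, $s,t>0$.
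\end{itemize}

\section{$p$-Laplacian for forms with a measurable weight}\label{S:plap}

From now on all weights satisfy \eqref{eq:a}.

\begin{definition}
A form $\omega\in L^p_\loc(\Omega;\Lambda^m)$ is a \textbf{solution} of \eqref{eq:om} if both equations hold in the sense of distributions. A \textbf{potential} of $\omega$ is a form $u\in L^p_\loc$ with $du=\omega$. A \textbf{solution} of \eqref{eq:u} is a potential $u$ of a solution of \eqref{eq:om} such that $d^*u=0$.
\end{definition}

If $u$ is any potential of a solution and $\zeta$ is a cut-off function, then $\zeta^pu$ is an admissible test form, by mollification. Young's inequality gives the Caccioppoli estimate
\begin{equation}\label{eq:cacc}
\int_{B_r}|\omega|^p\le\frac{C}{r^p}\int_{B_{2r}}|u|^p,\qquad C=C(n,p,a^+/a^-).
\end{equation}
The next lemma is the constant exponent case of the Meyers estimate in \cite[Section~4.1]{BSS}.

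\begin{lemma}\label{L:meyers}
Every solution of \eqref{eq:om} lies in $L^{p+\sigma}_\loc$ for some $\sigma=\sigma(n,p,a^+/a^-)>0$.
\end{lemma}

\begin{proof}
Choose $q\in(1,p)$ with $q\ge np/(n+p)$. In $B_{2r}\Subset\Omega$ take the Coulomb potential given by Theorem~\ref{A:gauge} with the exponent $q$. Then \eqref{eq:cacc} and the Sobolev inequality yield
\[
\Bigl(\fint_{B_r}|\omega|^p\Bigr)^{1/p}\le C\Bigl(\fint_{B_{2r}}|\omega|^q\Bigr)^{1/q}.
\]
Gehring's lemma \cite[Chapter~6]{Giu} concludes the proof.
\end{proof}

The regularity of potentials is tied to the Morrey decay of $\omega$ as follows.

\begin{lemma}\label{L:dict}
\emph{(i)} Let $u\in L^1_\loc$ be a form with $du,d^*u\in L^{p,\lambda}_\loc$, where $n-p<\lambda<n$. Then $u\in C^{0,\gamma}_\loc$ with $\gamma=1-(n-\lambda)/p$.

\emph{(ii)} Suppose that a solution $\omega$ of \eqref{eq:om} has, in a ball $B$, a potential in $L^q(B)$, where $p\le q\le\infty$. Then $\omega\in L^{p,\lambda}_\loc(B)$ with $\lambda=n-p-np/q$.
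\end{lemma}

\begin{proof}
(i) Let $\Gamma$ be the fundamental solution of $-\Delta$, and let $B\Subset\Omega$ be a ball. The form
\[
u-d^*\bigl(\Gamma*(1_B\,du)\bigr)-d\bigl(\Gamma*(1_B\,d^*u)\bigr)
\]
is harmonic in $B$. By H\"older's inequality, each component $f$ of $1_B\,du$ or $1_B\,d^*u$ satisfies $\int_{B_r}|f|\le Cr^{n-1+\gamma}$ on all balls. Let $r=|x-y|$. We use $|\nabla\Gamma|\le C|\cdot|^{1-n}$ in $B_{2r}(x)$, use $|\nabla^2\Gamma|\le C|\cdot|^{-n}$ outside this ball, and sum over dyadic annuli:
\[
|\nabla\Gamma*f(x)-\nabla\Gamma*f(y)|\le C\sum_{j\le2}(2^jr)^\gamma+Cr\sum_{j\ge1}(2^jr)^{\gamma-1}\le Cr^\gamma .
\]

(ii) Apply H\"older's inequality to the right-hand side of \eqref{eq:cacc}.
\end{proof}

We shall also use Hodge duality. If $\omega$ solves \eqref{eq:om}, then $\widetilde\omega=*(a|\omega|^{p-2}\omega)$ is a closed $(n-m)$-form, and
\begin{equation}\label{eq:dual}
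a^{1-p'}|\widetilde\omega|^{p'-2}\widetilde\omega=*\omega,\qquad |\widetilde\omega|^{p'}=a^{p'}|\omega|^p .
\end{equation}
Thus $\widetilde\omega$ solves \eqref{eq:om} with the exponent $p'$ and the weight $a^{1-p'}$.

\section{Optimal regularity for the first-order system}\label{S:main}

We first prove the Morrey bound. Its optimality is then shown in three stages: we compute a lamination hull, construct concentrating fields with values in it, and turn these fields into exact solutions.

\subsection{Morrey bounds for $\omega$}

\begin{theorem}\label{T:morrey}
Every solution of \eqref{eq:om} belongs to $L^{p,\lambda_*}_\loc(\Omega)$, with $\lambda_*$ given by \eqref{eq:lam}. If \eqref{eq:good} holds, it belongs to $L^{p,\lambda}_\loc(\Omega)$ for some $\lambda=\lambda(n,p,a^+/a^-)>n-p$.
\end{theorem}

\begin{proof}
I. (\textit{Case $k=0$}) Locally $\omega=d\phi$, where $\phi$ is a scalar solution. Theorem~\ref{A:dg} gives $\omega\in L^{p,n-p+\alpha p}_\loc$. This proves the second assertion. It also proves the first one for $p\le n$, since then $\lambda_*=n-p$.

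If $p>n$, then $\lambda_*=(p-n)/(p-1)$; the same exponent occurs in Baroni's estimates \cite{Bar} for measure data. Fix a nonnegative cut-off function $\zeta$, let $B_r\subset\{\zeta=1\}$, and test the equation with $\zeta\min\{(\phi-\inf_{B_r}\phi)_+,\ \osc_{B_r}\phi\}$. Together with Morrey's inequality this gives
\[
\int_{B_r}|\omega|^p\le C\osc_{B_r}\phi\int|\omega|^{p-1}|\nabla\zeta|\le C'r^{1-n/p}\Bigl(\int_{B_r}|\omega|^p\Bigr)^{1/p},
\]
which is the required bound.

II. (\textit{Case $k=n-2$}) We argue by duality, as in \cite{KK02}. The form $\widetilde\omega$ has degree one, so Case~I applies to it with the exponent $p'$. By \eqref{eq:dual}, $\omega$ belongs to $L^{p,\lambda_*}_\loc$ and to $L^{p,n-p'+\alpha p'}_\loc$. The last exponent exceeds $n-p$ if $p\ge2$.

III. (\textit{Case $k=n-1$}) The $n$-form $a|\omega|^{p-2}\omega$ is co-closed, hence locally constant. So $\omega$ is locally bounded.

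IV. (\textit{Case $1\le k\le n-3$}) The first assertion is trivial. Lemma~\ref{L:meyers} gives $\omega\in L^{p,\lambda}_\loc$ with $\lambda=n\sigma/(p+\sigma)>0$, and this exceeds $n-p$ if $p\ge n$.
\end{proof}

The rest of the section is devoted to our main result.

\begin{theorem}\label{T:main}
Let $0\le k\le n-2$, $1<p<\infty$ and $\lambda>\lambda_*$. There exist a number $K>1$, a measurable weight $a:B_1\to\{K^{-1},K\}$ and a solution $\omega\in L^p(B_1;\Lambda^{k+1})$ of \eqref{eq:om} such that $\omega\notin L^{p,\lambda}(B)$ for every ball $B\subset B_1$.
\end{theorem}

Accordingly, we assume below that $1\le m\le n-1$.

\subsection{The hull of proportional pairs}

Let
\[
\mathcal P=\{(\xi,s\xi):\ \xi\in\Lambda^m\setminus\{0\},\ s>0\}\subset Z .
\]
Fix an orthonormal basis. For $h\in\R^{\mathcal T}$, let $e^h\xi$ be the form with components $e^{h_I}\xi_I$. All operations in $\R^{\mathcal T}$ are componentwise, and real numbers are regarded as constant elements. Define $\chi_i\in\R^{\mathcal T}$ to be $1$ if $i\in I$ and $0$ otherwise. Then
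\begin{equation}\label{eq:sum}
\chi_1+\dots+\chi_n=m .
\end{equation}
The first lemma is the usual rule of arithmetic and harmonic means for a layered medium.

\begin{lemma}\label{L:split}
Let $\xi\in\Lambda^m$, $h,g\in\R^{\mathcal T}$ and $1\le i\le n$. Put $\xi^\pm=e^{\chi_i(\mp g-\log\cosh g)}\xi$. Then the two pairs $(\xi^\pm,e^{h\pm g}\xi^\pm)$ differ by an element of $\mathcal W$, and their midpoint is
\[
\bigl(\xi,\ e^{h+(1-2\chi_i)\log\cosh g}\xi\bigr).
\]
\end{lemma}

\begin{proof}
The $I$-th components of the two pairs are
\[
\bigl(\xi_I,\ e^{h_I\pm g_I}\xi_I\bigr)\quad\text{if }i\notin I,\qquad
\Bigl(\frac{e^{\mp g_I}\xi_I}{\cosh g_I},\ \frac{e^{h_I}\xi_I}{\cosh g_I}\Bigr)\quad\text{if }i\in I .
\]
This gives the midpoint, and shows that the difference lies in $\mathcal W$ with $\nu=e^i$.
\end{proof}

Although $\mathcal P$ has large codimension in $Z$, laminates of small amplitude fill a whole neighbourhood of it.

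\begin{proposition}\label{P:open}
If $E$ is a relatively open subset of $\mathcal P$, then $E^\lc$ is open in $Z$.
\end{proposition}

\begin{proof}
I. (\textit{Removing a small anisotropy}) Put
\[
N_\varepsilon(\xi,h)=\bigl\{(e^y\xi,\ e^{h+c+y}\xi):\ y\in\R^{\mathcal T},\ c\in\R,\ \max_I|y_I|\le\varepsilon,\ |c|\le\varepsilon\bigr\}.
\]
Call $f\in\R^{\mathcal T}$ \emph{removable} if for every $\varepsilon>0$ there is $t_0>0$ such that
\[
(\xi,e^{h+tf}\xi)\in N_\varepsilon(\xi,h)^\lc\qquad\text{for all }\xi\in\Lambda^m,\ h\in\R^{\mathcal T},\ 0\le t\le t_0 .
\]
Constants of either sign are removable, and so are positive multiples of removable elements.

A sum of removable elements $f_1,f_2$ is removable. Indeed, for small $t$ the pair $(\xi,e^{h+tf_2+tf_1}\xi)$ lies in the hull of $N_\varepsilon(\xi,h+tf_2)$. Each point $(e^y\xi,e^{h+c+tf_2}e^y\xi)$ of the latter set lies in $N_\varepsilon(e^y\xi,h+c)^\lc$, which is contained in $N_{2\varepsilon}(\xi,h)^\lc$.

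Suppose that $\chi\in\R^{\mathcal T}$ takes only the values $0$ and $1$, and that both $\chi$ and $-\chi$ are removable. Apply Lemma~\ref{L:split} with $g=t\chi$, so that $\log\cosh g=(\log\cosh t)\chi$, and then remove $\pm t\chi$ from the two endpoints. This shows that $(1-2\chi_i)\chi$ is removable. Adding $-\chi$, we find that $-\chi_i\chi$ is removable for every $i$. By \eqref{eq:sum},
\[
\chi_i\chi=m\chi+\sum_{j\ne i}(-\chi_j\chi)
\]
is removable as well.

Starting from $\chi=1$, we conclude by induction that $\pm\prod_{i\in I}\chi_i$ is removable for every $I\in\mathcal T$. These products form the standard basis of $\R^{\mathcal T}$. Removing one coordinate at a time, we obtain for each $\varepsilon>0$ a number $\delta>0$ such that
\begin{equation}\label{eq:remove}
(\xi,e^{h+f}\xi)\in N_\varepsilon(\xi,h)^\lc\qquad\text{for all }\xi,\ h\text{ and }\max_I|f_I|\le\delta .
\end{equation}

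II. (\textit{Choice of the basis}) Let $(\xi_0,s\xi_0)\in E$. As a function of the basis, each component of $\xi_0$ is real analytic on the connected manifold $SO(n)$ and does not vanish identically. Hence there is an orthonormal basis in which all the components of $\xi_0$ are nonzero. In this basis, every pair close to $(\xi_0,s\xi_0)$ has the form $(\xi,e^{\log s+f}\xi)$, with $\xi$ close to $\xi_0$ and $f$ small. For such $\xi$ and small $\varepsilon$ we have $N_\varepsilon(\xi,\log s)\subset E$.

By \eqref{eq:remove}, $E$ is therefore contained in the interior $E'$ of $E^\lc$. Thus $E^\lc=(E')^\lc$, and this set is open.
\end{proof}

\begin{proposition}\label{P:hull}
$\mathcal P^\lc=\{(\xi,\eta)\in Z:\ \ip\xi\eta>0\}$.
\end{proposition}

\begin{proof}
The pairing is positive on $\mathcal P$ and affine along $\mathcal W$, so it is positive on $\mathcal P^\lc$. We prove the opposite inclusion.

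I. (\textit{Two simple forms}) Let $\xi=a_1\wedge\dots\wedge a_m$ and $\eta=b_1\wedge\dots\wedge b_m$, with $\ip\xi\eta=\det(a_i\cdot b_j)>0$. After a linear change of the $b_j$ with determinant one, we may assume that $a_i\cdot b_j=c\,\delta_{ij}$ with $c>0$. Let $\Pi$ be the orthogonal projection onto $\{a_1,\dots,a_m\}^\perp$. The symmetric matrix
\[
S=\Pi+c^{-1}\sum_jb_j\otimes b_j
\]
is positive definite, and $Sa_i=b_i$. In an eigenbasis of $S$, with eigenvalues $e^{s_i}$, we thus have $\eta=e^h\xi$, where $h=\sum_is_i\chi_i$. By \eqref{eq:sum},
\[
h=\text{const}+\sum_it_i(1-2\chi_i),\qquad t_i=\tfrac12\bigl(\max_js_j-s_i\bigr)\ge0 .
\]
Apply Lemma~\ref{L:split} with a constant $g$ such that $\log\cosh g=t_i$. At both endpoints the $i$-th term of the sum is replaced by a constant, and the first form remains nonzero. After doing this for $i=1,\dots,n$ we arrive at $2^n$ points of $\mathcal P$. Hence $(\xi,\eta)\in\mathcal P^\lc$.

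II. (\textit{Adding simple forms}) Fix $\xi\ne0$ and suppose that
\begin{equation}\label{eq:hyp}
(\xi,\zeta)\in\mathcal P^\lc\qquad\text{for every simple }\zeta\text{ with }\ip\xi\zeta>0 .
\end{equation}
We claim that then $(\xi,\eta)\in\mathcal P^\lc$ for every $\eta$ with $\ip\xi\eta>0$.

Let $(\xi,\eta')\in\mathcal P^\lc$, and let $\zeta$ be as in \eqref{eq:hyp}. The set $\mathcal P^\lc$ is open by Proposition~\ref{P:open}, so it contains $(\xi,\zeta+\eta'/T)$ for some $T>1$. By scaling it contains $(\xi,\eta'+T\zeta)$. Since $(0,\zeta)\in\mathcal W$, it also contains $(\xi,\eta'+\zeta)$. Now choose $\delta>0$ so small that $\ip{\xi}{\eta-\delta\xi}>0$. By Lemma~\ref{A:simple}, $\eta-\delta\xi$ is a finite sum of forms $\zeta$ as in \eqref{eq:hyp}. Adding them one by one, starting from $\eta'=\delta\xi$, proves the claim.

The same argument works with the two entries of the pair exchanged.

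III. (\textit{Conclusion}) By Step~I and the exchanged version of Step~II, $\mathcal P^\lc$ contains every pair with positive pairing whose second entry is simple. So \eqref{eq:hyp} holds for all $\xi\ne0$, and Step~II completes the proof.
\end{proof}

We now bring in the exponent $p$. For $K,L>1$ define
\begin{gather*}
\mathcal P_K=\{(\xi,a|\xi|^{p-2}\xi):\ \xi\ne0,\ K^{-1}<a<K\},\qquad \mathcal U_K=\mathcal P_K^\lc,\\
\mathcal C_L=\{(\xi,\eta)\ne0:\ |\xi|^p+|\eta|^{p'}\le L\ip\xi\eta\}.
\end{gather*}

\begin{corollary}\label{C:U}
The set $\mathcal U_K$ is open and connected, and $\mathcal U_K\subset\mathcal C_{L'}$ with $L'=K+K^{p'-1}$. Conversely, for every $L$ there is $K$ such that $\mathcal C_L\subset\mathcal U_K$.
\end{corollary}

\begin{proof}
The set $\mathcal P_K$ is relatively open in $\mathcal P$, and it is connected because $\dim\Lambda^m\ge2$. So $\mathcal U_K$ is open and connected. The function $|\xi|^p+|\eta|^{p'}-L'\ip\xi\eta$ is nonpositive on $\mathcal P_K$ and convex along $\mathcal W$, which gives the first inclusion.

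By Proposition~\ref{P:hull}, the increasing open sets $\mathcal U_K$ cover $\{\ip\xi\eta>0\}$. One of them contains the compact set $\mathcal C_L\cap\{\ip\xi\eta=1\}$. Both $\mathcal C_L$ and $\mathcal U_K$ are invariant under $(\xi,\eta)\mapsto(t\xi,t^{p-1}\eta)$, $t>0$, so the second inclusion follows.
\end{proof}

\subsection{Concentrating fields}

So far the degree has played no role. It enters through the next result.

\begin{proposition}\label{P:conc}
Let $0<\mu<n-\lambda_*$. There exist $z_*\in Z$, $L>1$ and $c>0$ with the following property. For every $\kappa\in(0,1/2)$ there is a perturbation $w^\kappa$ in $B_1$ such that $(\omega,\tau)=z_*+w^\kappa$ satisfies
\[
(\omega,\tau)\in\mathcal C_L\ \text{ and }\ \ip\omega\tau\ge c\quad\text{in }B_1,\qquad |\omega|^p\ge c\,\kappa^{-\mu}\quad\text{in }B_\kappa .
\]
\end{proposition}

\begin{proof}
Let $R=(|x|^2+\kappa^2)^{1/2}$. Let $\zeta\in C_c^\infty(B_1)$ be radial and nonincreasing, with $\zeta=1$ on $B_{1/2}$. A small number $\delta>0$ will be fixed below. No constant in this proof depends on $\kappa$. It suffices to construct $(\omega,\tau)$ such that
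\begin{equation}\label{eq:three}
|\omega|\le Cg^{1/p},\qquad|\tau|\le Cg^{1/p'},\qquad\ip\omega\tau\ge C^{-1}g
\end{equation}
for a function $g$ comparable to $1+\delta\zeta R^{-\mu}$. Indeed, the last two inequalities imply $|\omega|\ge C^{-2}g^{1/p}$.

I. (\textit{Case $m\in\{1,n-1\}$}) Here $\mu<\min\{mp,(n-m)p'\}$. Put $g=1+\delta\zeta R^{-\mu}$ and $\ell=-x\cdot\nabla g/g$. We have $0\le\ell\le\mu$ in $B_{1/2}$ and $0\le\ell\le C\delta$ elsewhere. Thus $0\le\ell\le\mu$ everywhere if $\delta$ is small. Fix a unit form $\xi\in\Lambda^m$, and let $\xi_N$ and $\xi_T$ be its normal and tangential parts with respect to $x/|x|$. Define
\begin{align*}
\omega&=\frac1m\,d\bigl(g^{1/p}\,x\into\xi\bigr)=g^{1/p}\Bigl(\xi-\frac{\ell}{mp}\,\xi_N\Bigr),\\
\tau&=-\frac1{n-m}\,d^*\bigl(g^{1/p'}x\wedge\xi\bigr)=g^{1/p'}\Bigl(\xi-\frac{\ell}{(n-m)p'}\,\xi_T\Bigr).
\end{align*}
This pair differs from $z_*=(\xi,\xi)$ by a perturbation. It satisfies \eqref{eq:three}, because
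\[
\ip\omega\tau=g\Bigl[\Bigl(1-\frac{\ell}{mp}\Bigr)|\xi_N|^2+\Bigl(1-\frac{\ell}{(n-m)p'}\Bigr)|\xi_T|^2\Bigr].
\]

II. (\textit{Case $2\le m\le n-2$}) Here $n\ge4$, and $\mu$ is any number in $(0,n)$. Write $x=(x',x'')\in\R^4\times\R^{n-4}$. We first prescribe the energy flux. Put
\[
\varepsilon=\frac{n-\mu}{\mu},\qquad b=\delta\zeta R^{-\mu-2},\qquad g=1+b\,(|x'|^2+\varepsilon R^2),\qquad V=\bigl(g\,x',\ b|x'|^2x''\bigr).
\]
Then $V=(x',0)+\delta\zeta V_0$, where $V_0=R^{-\mu-2}|x'|^2x+\varepsilon R^{-\mu}(x',0)$. Since $\varepsilon\mu=n-\mu$ and $|x|\le R$,
\[
\Div V_0=R^{-\mu}\Bigl[\frac{|x'|^2}{R^2}\Bigl(n+2-(\mu+2)\frac{|x|^2}{R^2}-\varepsilon\mu\Bigr)+4\varepsilon\Bigr]\ge4\varepsilon R^{-\mu}.
\]
Therefore, if $\delta$ is small,
\begin{equation}\label{eq:divV}
\Div V\ge4+4\varepsilon\delta\zeta R^{-\mu}-C\delta\ge C^{-1}g .
\end{equation}

Next we factor this flux. Introduce the $1$-forms
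\[
\vartheta=x_1dx_2-x_2dx_1+x_3dx_4-x_4dx_3,\qquad
\gamma_j=dx_j-\frac{b\,x_j}{g}\,x'\cdot dx'\quad(5\le j\le n).
\]
A direct computation gives $\vartheta\wedge d\vartheta=2\,x'\into(dx_1\wedge\dots\wedge dx_4)$. We claim that
\begin{equation}\label{eq:flux}
g\,\vartheta\wedge d\vartheta\wedge\gamma_5\wedge\dots\wedge\gamma_n=2\,V\into dV .
\end{equation}
Contraction with $V$ annihilates both sides, since $V\into\gamma_j=0$ and $V\into(\vartheta\wedge d\vartheta)=0$. The exterior product of $x'\cdot dx'$ with either side is $2g|x'|^2dV$. These two properties determine an $(n-1)$-form wherever $x'\ne0$, and \eqref{eq:flux} follows by continuity.

Since $2\le m\le n-2$, we may define forms of degrees $m-1$ and $n-m-1$ by
\[
u=g^{1/p}\,\vartheta\wedge\gamma_5\wedge\dots\wedge\gamma_{m+2},\qquad
v=g^{1/p'}\,\vartheta\wedge\gamma_{m+3}\wedge\dots\wedge\gamma_n,
\]
where an empty product equals $1$. Let $\omega=du$ and $*\tau=dv$. Outside the support of $\zeta$, the forms $u$ and $v$ coincide with fixed linear forms. Hence $(\omega,\tau)$ differs by a perturbation from a constant pair $z_*$ that is independent of $\kappa$.

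As $\vartheta\wedge\vartheta=0$, the only term of $dv$ that contributes to $u\wedge dv$ is the one in which $\vartheta$ is differentiated. So $u\wedge dv$ is the left-hand side of \eqref{eq:flux}, and
\[
\ip\omega\tau\,dV=d(u\wedge dv)=2\Div V\,dV .
\]
With \eqref{eq:divV} this gives the third inequality in \eqref{eq:three}.

Finally, $R^2b+R^3|\nabla b|\le Cg$. Therefore $R|\nabla g|\le Cg$ and $|\gamma_j|+R|\nabla\gamma_j|\le C$. Since $|\vartheta|\le R$ and $d\vartheta$ is constant, the first two inequalities in \eqref{eq:three} follow.
\end{proof}

\subsection{Construction of irregular solutions}

Let $\lambda>\lambda_*$. Choose $\mu\in(0,n-\lambda_*)$ with $n-\mu<\lambda$, and take $z_*,L,c$ from Proposition~\ref{P:conc}. By Corollary~\ref{C:U} we can fix $K$ such that
\[
\mathcal C_{2L}\subset\mathcal U:=\mathcal U_K .
\]
In particular, $z_*\in\mathcal U$. The continuous function
\[
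G(\xi,\eta)=\min_{K^{-1}\le a\le K}\bigl|\eta-a|\xi|^{p-2}\xi\bigr|
\]
vanishes on $\mathcal P_K$.

\begin{lemma}\label{L:pert}
Let $O\subset\R^n$ be nonempty, bounded and open, and let $z_0\in\mathcal U$.

\emph{(i)} For every $\varepsilon>0$ there is a perturbation $w$ in $O$ such that $z_0+w$ takes values in $\mathcal U$ and $\int_OG(z_0+w)<\varepsilon$.

\emph{(ii)} There is a perturbation $w$ in $O$ such that $z_0+w$ takes values in $\mathcal U$ and equals $z_*$ on some ball.
\end{lemma}

\begin{proof}
(i) We use induction on the least $j$ with $z_0\in\mathcal P_K^{(j)}$. For $j=0$ take $w=0$. Otherwise $z_0$ is an interior point of a segment $[z_1,z_2]\subset\mathcal U$ with $z_2-z_1\in\mathcal W$ and $z_1,z_2\in\mathcal P_K^{(j-1)}$. The set $\mathcal U$ is open and $G$ is bounded near the segment. So Lemma~\ref{A:osc} gives a perturbation for which $z_0+w$ takes values in $\mathcal U$, equals $z_1$ and $z_2$ on open sets $O_1$ and $O_2$, and satisfies $\int_{O\setminus(O_1\cup O_2)}G(z_0+w)<\varepsilon/3$. It remains to apply the induction hypothesis in $O_1$ and $O_2$.

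(ii) The set $\mathcal U$ is open and connected, and $\mathcal W$ contains the coordinate axes of $Z$. Hence $z_0$ is joined to $z_*$ by a polygonal path in $\mathcal U$ whose edges have directions in $\mathcal W$. Extend the first edge slightly beyond $z_0$ and apply Lemma~\ref{A:osc}. The resulting field equals the next vertex on a nonempty open set. Repeat the construction inside this set until $z_*$ is reached.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
I. (\textit{The function space}) Let $X_0$ be the set of fields $z=(\omega,\tau)=z_*+w$ with values in $\mathcal U$, where $w$ is a perturbation in $B_1$. Integration by parts shows that $\int_{B_1}\ip\omega\tau$ is the same for all $z\in X_0$. By Corollary~\ref{C:U}, $X_0$ is therefore bounded in $L^p\times L^{p'}$. Its weak closure $X$, with the weak topology, is a nonempty compact metrizable space. Every element of $X$ satisfies $d\omega=0$ and $d^*\tau=0$.

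The identity map $X\to L^1(B_1;Z)$ is the pointwise limit of mollification operators, which are continuous on $X$. By Theorem~\ref{A:baire}, its points of continuity form a residual set $X_1\subset X$.

We shall insert perturbations by freezing. Let $z\in X_0$ and $x_0\in B_1$, and let $w$ be a perturbation in $B_1$ such that $z(x_0)+w$ takes values in $\mathcal U$. Then
\begin{equation}\label{eq:insert}
z+w\Bigl(\frac{\cdot-x_0}{r}\Bigr)\in X_0\qquad\text{for all }0<r\le r_0 .
\end{equation}
Here $r_0$ depends only on $z$, on $x_0$, and on a lower bound for the distance between the range of $z(x_0)+w$ and $Z\setminus\mathcal U$.

II. (\textit{Elements of $X_1$ are solutions}) Let $z\in X_0$ and $j\in\mathbb N$. By Lemma~\ref{L:pert}(i) and \eqref{eq:insert}, in each sufficiently small ball around any given point we can perturb $z$ so that the mean value of $G$ over that ball is less than $1/j$. Vitali's theorem provides finitely many disjoint balls of this kind, with radii below $1/j$, that cover $B_1$ up to a set of measure $1/j$. Perturbing $z$ in all of them, we obtain $z_j\in X_0$ with $\int G(z_j)\to0$.

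The differences $z_j-z$ are bounded in $L^p\times L^{p'}$, have mean value zero on each of the balls, and vanish elsewhere. Thus $z_j\to z$ in $X$. By a diagonal argument, every $z\in X$ is the limit of a sequence $z_j\in X_0$ with $\int G(z_j)\to0$. If $z\in X_1$, the convergence holds in $L^1$, and Fatou's lemma gives $G(z)=0$ almost everywhere. This means that
\[
\tau=a|\omega|^{p-2}\omega,\qquad K^{-1}\le a\le K,
\]
where $a=|\tau|/|\omega|^{p-1}$ on $\{\omega\ne0\}$ and $a=K$ elsewhere. So $\omega$ solves \eqref{eq:om}.

III. (\textit{The weight takes two values}) Let $z\in X_1$, and suppose that $K^{-1}<a<K$ on a set of positive measure. On this set $z\in\mathcal P_K\subset\mathcal U$. Hence there is an open ball $D\Subset\mathcal U$ with $|\{z\in D\}|>0$. Choose $\bar w\in\mathcal W\setminus\{0\}$ so small that $\overline D+[-\bar w,\bar w]\subset\mathcal U$.

Take $z_j\in X_0$ converging to $z$ in $X$, and hence in $L^1$. For large $j$ the measures of the open sets $O_j=\{z_j\in D\}$ are bounded away from zero. Apply Lemma~\ref{A:osc} in $O_j$ to the segment $[-\bar w,\bar w]$ and its midpoint. This gives perturbations $w_j$ such that $z_j+w_j\in X_0$, $w_j\rightharpoonup0$ and $\liminf\|w_j\|_{L^1}>0$. Then $z_j+w_j$ converges to $z$ in $X$ but not in $L^1$, contrary to $z\in X_1$. Therefore $a\in\{K^{-1},K\}$ almost everywhere.

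IV. (\textit{The Morrey bound fails generically}) For a ball $B\subset B_1$ and $N\in\mathbb N$ let
\[
F_{B,N}=\Bigl\{(\omega,\tau)\in X:\ \int_{B_s(x)}|\omega|^p\le Ns^\lambda\ \text{ for all }B_s(x)\subset B\Bigr\}.
\]
This set is closed by weak lower semicontinuity. To show that it has empty interior, it is enough to approximate each $z\in X_0$ by elements of $X_0\setminus F_{B,N}$.

Let $x_0$ be the centre of $B$. Lemma~\ref{L:pert}(ii) gives a perturbation $w$ in $B_1$ such that $z(x_0)+w$ takes values in $\mathcal U$ and equals $z_*$ on a ball $B_\varrho(y)$. Put
\[
W^\kappa=w+w^\kappa\Bigl(\frac{\cdot-y}{\varrho}\Bigr).
\]
The range of $z(x_0)+W^\kappa$ lies in the union of a fixed compact subset of $\mathcal U$ and the set $\mathcal C'=\mathcal C_L\cap\{\ip\xi\eta\ge c\}$. On $\mathcal C'$ both $|\xi|$ and $|\eta|$ are bounded away from zero, and $|\xi||\eta|\le L\ip\xi\eta$. A small displacement of a point of $\mathcal C'$ therefore changes $|\xi|$, $|\eta|$ and $\ip\xi\eta$ by factors that are uniformly close to one. So $\mathcal C'$ has positive distance from $Z\setminus\mathcal C_{2L}$, and hence from $Z\setminus\mathcal U$.

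It follows from \eqref{eq:insert} that
\[
z^{r,\kappa}=(\omega^{r,\kappa},\tau^{r,\kappa}):=z+W^\kappa\Bigl(\frac{\cdot-x_0}{r}\Bigr)\in X_0\qquad\text{for }r\le r_0,
\]
with $r_0$ independent of $\kappa$. We may assume that $B_{r_0}(x_0)\subset B$. The fields $z^{r,\kappa}$ are bounded in $L^p\times L^{p'}$ and coincide with $z$ outside $B_r(x_0)$. Thus they tend to $z$ in $X$ as $r\to0$, uniformly in $\kappa$. On the other hand, for fixed $r$, small $\kappa$ and $s=r\varrho\kappa$, Proposition~\ref{P:conc} gives
\[
s^{-\lambda}\int_{B_s(x_0+ry)}|\omega^{r,\kappa}|^p\ge c'(r\varrho)^{n-\lambda}\kappa^{n-\mu-\lambda}.
\]
The right-hand side tends to infinity as $\kappa\to0$. So $z^{r,\kappa}\notin F_{B,N}$ for small $\kappa$, as required.

By Baire's theorem, some element of $X_1$ lies outside $F_{B,N}$ for all $N$ and all balls $B$ with rational centre and radius. By Steps~II and III, it has all the asserted properties.
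\end{proof}

\section{Results for the second-order system}\label{S:second}

\subsection{H\"older continuity of solutions}

\begin{theorem}\label{T:holder}
Let $n\ge2$, $0\le k\le n-1$ and $1<p<\infty$.

\emph{(i)} If \eqref{eq:good} holds, then every solution of \eqref{eq:u} belongs to $C^{0,\gamma}_\loc(\Omega)$ for some $\gamma=\gamma(n,p,a^+/a^-)>0$.

\emph{(ii)} If \eqref{eq:good} fails, there are a two-valued weight and a solution $u\in W^{1,p}(B_1;\Lambda^k)$ of \eqref{eq:u} that is essentially unbounded on every ball $B\subset B_1$. The same is true of every other potential of $du$.
\end{theorem}

\begin{proof}
Part (i) follows from Theorem~\ref{T:morrey} and Lemma~\ref{L:dict}(i).

If \eqref{eq:good} fails, then either $1\le k\le n-3$ and $p<n$, or $k=n-2\ge1$ and $p<2$. In both cases $\lambda_*<n-p$. Take $a$ and $\omega$ from Theorem~\ref{T:main} with $\lambda=n-p$, and let $u$ be the Coulomb potential given by Theorem~\ref{A:gauge}. By Lemma~\ref{L:dict}(ii) with $q=\infty$, no potential of $\omega$ is bounded on any ball.
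\end{proof}

\subsection{Higher integrability}

\begin{theorem}\label{T:int}
Let $1\le k\le n-3$ and $q_1>p>1$. There are a two-valued weight and a solution $u\in W^{1,p}(B_1;\Lambda^k)$ of \eqref{eq:u} such that $du\notin L^{q_1}(B)$ for every ball $B\subset B_1$. If $p<n$ and $q_2>np/(n-p)$, one can also arrange that $u\notin L^{q_2}(B)$ for every ball $B\subset B_1$.
\end{theorem}

\begin{proof}
Here $\lambda_*=0$. Apply Theorem~\ref{T:main} with a positive $\lambda$ smaller than $n(1-p/q_1)$ and, in the second case, also smaller than $n-p-np/q_2$. Take the Coulomb potential, and use H\"older's inequality and Lemma~\ref{L:dict}(ii).
\end{proof}

\subsection{Systems of Lam\'e type}

\begin{theorem}\label{T:lame}
Let $n\ge2$ and $0\le k\le n$. The following are equivalent.

\emph{(i)} For all weights $a,b$ satisfying \eqref{eq:a}, every $u\in W^{1,2}_\loc(\Omega;\Lambda^k)$ with $d^*(a\,du)+d(b\,d^*u)=0$ in an open set $\Omega\subset\R^n$ is locally H\"older continuous.

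\emph{(ii)} $k\in\{0,n\}$, or $n\le3$, or $(n,k)=(4,2)$.
\end{theorem}

\begin{proof}
For $k\in\{0,n\}$ the equation is scalar and Theorem~\ref{A:dg} applies. For $1\le k\le n-1$, condition (ii) means that $n-2\le k\le2$. If it fails, then $k$ or $n-k$ lies between $1$ and $n-3$. The solution from Theorem~\ref{T:holder}(ii) with $p=2$, or its Hodge dual, is then a counterexample to (i).

Suppose that $n-2\le k\le2$. The form $d^*(a\,du)=-d(b\,d^*u)$ is closed and co-closed, hence smooth. Locally it equals $d^*F$ for a smooth form $F$, so $*(a\,du-F)$ is closed. If $k=n-1$, it follows that $du$ is locally bounded. If $k=n-2$, then locally $*(a\,du-F)=d\phi$, and the identity $ddu=0$ becomes
\[
\Div\bigl(a^{-1}(\nabla\phi+*F)\bigr)=0 .
\]
Theorem~\ref{A:dg} gives $du\in L^{2,\lambda}_\loc$ for some $\lambda>n-2$. Since $n-k\ge n-2$, the same reasoning applies to $*u$ and gives such a bound for $d^*u$. Lemma~\ref{L:dict}(i) completes the proof.
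\end{proof}

\subsection{An explicit example and variable exponents}

The following solution is a four-dimensional relative of the homogeneous planar examples of Piccinini and Spagnolo \cite{PS}.

\begin{theorem}\label{T:explicit}
Let $0<\beta<1$. In $\R^4$ put
\[
D=\frac{x_1^2+x_2^2+\beta^2(x_3^2+x_4^2)}{|x|^2},\qquad a=D^2e^D,\qquad u=\frac{|x|^{2\beta-2}}{D}\,(x_1dx_2-x_2dx_1).
\]
Then $\beta^4\le a\le e$, $u\in W^{1,2}_\loc(\R^4;\Lambda^1)$, $d^*(a\,du)=0$ and $d^*u=0$. The form $u$ is discontinuous for $\beta=1/2$ and unbounded near the origin for $\beta<1/2$.
\end{theorem}

\begin{proof}
Let $v=|x|^{2\beta-2}e^D(x_3dx_4-x_4dx_3)$. The coefficients of $u$ and $v$ are smooth away from the origin and homogeneous of degree $2\beta-1>-1$. So both forms lie in $W^{1,2}_\loc$, and $u$ behaves at the origin as stated. Also $d^*u=0$, because $u$ is a rotation field multiplied by a function invariant under that rotation. It remains to check that $a\,{*du}=\beta\,dv$ almost everywhere.

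Put $P=x_1^2+x_2^2$, $Q=x_3^2+x_4^2$, $S=P+Q$ and $t=P/S$, so that $D=\beta^2+(1-\beta^2)t$. Let $\theta_1,\theta_2$ be the polar angles in the two coordinate planes. Then $u=f\,d\theta_1$ and $v=h\,d\theta_2$, where $f=S^\beta t/D$ and $h=S^\beta(1-t)e^D$. Using $(t/D)'=\beta^2/D^2$ and $((1-t)e^D)'=-De^D$, we find
\begin{align*}
f_P&=\beta S^{\beta-1}D^{-2}\bigl(tD+\beta(1-t)\bigr),& f_Q&=\beta S^{\beta-1}D^{-2}\,t\,(D-\beta),\\
h_Q&=S^{\beta-1}e^D\bigl(tD+\beta(1-t)\bigr),& h_P&=S^{\beta-1}e^D(1-t)(\beta-D).
\end{align*}
Thus $af_P=\beta h_Q$ and $aQf_Q=-\beta Ph_P$. Since
\[
*(dP\wedge d\theta_1)=dQ\wedge d\theta_2,\qquad *(dQ\wedge d\theta_1)=-\frac QP\,dP\wedge d\theta_2,
\]
this is the required identity.
\end{proof}

The example also shows that the vanishing log-H\"older condition in \cite[Section~5.2]{BSS} cannot be replaced by the ordinary one.

\begin{corollary}\label{C:px}
There are a ball $B\subset\R^4$, a log-H\"older continuous exponent $p:B\to[3/2,5/2]$ and a $1$-form $u$, unbounded near the centre of $B$, such that
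\[
\int_B\bigl(|u|+|\nabla u|\bigr)^{p(x)}<\infty,\qquad d^*\bigl(|du|^{p(x)-2}du\bigr)=0,\qquad d^*u=0 .
\]
\end{corollary}

\begin{proof}
Take $u$ and $a$ from Theorem~\ref{T:explicit} with $\beta<1/2$. Since $f_P>0$, the function $|du|$ is smooth and positive away from the origin, and it is homogeneous of degree $2\beta-2$. In a small ball $B$ around the origin define
\[
p=2+\frac{\log a}{\log|du|},\qquad p(0)=2 .
\]
Then $|du|^{p(x)-2}=a$, which gives the equation. The integral is finite because $|u|+|\nabla u|\le C|du|$ in $B$ and $|du|^{p(x)}=a|du|^2$. By homogeneity,
\[
|p(x)-2|+|x||\nabla p(x)|\le\frac{C}{\log(1/|x|)} .
\]
Use the bound for $p-2$ when $|x-y|\ge|x|/2$, and the bound for $\nabla p$ otherwise. In both cases $|p(x)-p(y)|\le C/\log(1/|x-y|)$.
\end{proof}

\section{Appendix}\label{S:app}

\subsection{Div-curl systems and other quoted results}

\begin{theorem}[\cite{ISS}; see also {\cite[Section~6.3]{BSS}}]\label{A:gauge}
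Let $1<q<\infty$ and $1\le m\le n$, and let $\omega\in L^q(B_r;\Lambda^m)$ be closed. There is $u\in W^{1,q}(B_r;\Lambda^{m-1})$ with $du=\omega$, $d^*u=0$ and
\[
r^{-1}\|u\|_{L^q(B_r)}+\|\nabla u\|_{L^q(B_r)}\le C(n,q)\|\omega\|_{L^q(B_r)} .
\]
\end{theorem}

\begin{theorem}[\cite{DG57}, {\cite[Chapter~7]{Giu}}]\label{A:dg}
Let a scalar function $\phi\in W^{1,p}_\loc$ satisfy $\Div(a|\nabla\phi|^{p-2}\nabla\phi)=\Div F$, with $F\in L^\infty_\loc$ and $a$ as in \eqref{eq:a}. Then $\phi\in C^{0,\alpha}_\loc$ for some $\alpha=\alpha(n,p,a^+/a^-)\in(0,1)$. By the Caccioppoli inequality, $\nabla\phi\in L^{p,n-p+\alpha p}_\loc$.
\end{theorem}

\begin{theorem}[Baire; see {\cite[Section~24]{Kec}}]\label{A:baire}
A pointwise limit of a sequence of continuous maps from a complete metric space to a separable metric space is continuous at every point of a residual set.
\end{theorem}

\subsection{Localized plane waves}

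\begin{lemma}\label{A:osc}
Let $z_2-z_1\in\mathcal W\setminus\{0\}$ and $z_0=(1-t)z_1+tz_2$ with $0<t<1$. Let $O$ be nonempty, bounded and open, and let $\varepsilon>0$. There is a perturbation $w=(d\varphi,d^*\psi)$ in $O$ with the following properties: $|\varphi|+|\psi|\le\varepsilon$; the values of $z_0+w$ lie within distance $\varepsilon$ of $[z_1,z_2]$; and $z_0+w=z_i$ on nonempty open sets $O_i\subset O$, $i=1,2$, with $|O\setminus(O_1\cup O_2)|\le\varepsilon$.
\end{lemma}

\begin{proof}
Write $z_2-z_1=(\alpha,\beta)$, where $\nu\wedge\alpha=0$, $\nu\into\beta=0$ and $|\nu|=1$. By mollifying a sawtooth function we get a smooth $1$-periodic function $H$ with $-t\le H'\le1-t$, whose derivative takes the two extreme values on open intervals filling almost the whole period. Let $\zeta\in C_c^\infty(O;[0,1])$ equal $1$ on an open set of almost full measure. Put
\[
\varphi=\frac{\zeta}{j}H(jx\cdot\nu)\,\nu\into\alpha,\qquad\psi=-\frac{\zeta}{j}H(jx\cdot\nu)\,\nu\wedge\beta .
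\]
Then $w=\zeta H'(jx\cdot\nu)\,(\alpha,\beta)+O(|\nabla\zeta|/j)$. It remains to take $j$ large.
\end{proof}

\subsection{An algebraic lemma}

\begin{lemma}\label{A:simple}
Let $\xi,\eta\in\Lambda^m$ and $\ip\xi\eta>0$. Then $\eta$ is a finite sum of simple forms $\zeta_i$ with $\ip\xi{\zeta_i}>0$.
\end{lemma}

\begin{proof}
Such sums form a nonempty convex cone. If $\eta$ does not belong to it, there is $\theta\in\Lambda^m\setminus\{0\}$ that is nonnegative on the cone and satisfies $\ip\theta\eta\le0$. Consider the multilinear functions
\[
\Xi=\ip{\xi}{b_1\wedge\dots\wedge b_m},\qquad\Theta=\ip{\theta}{b_1\wedge\dots\wedge b_m}.
\]
We have $\Theta\ge0$ on the nonempty open set $\{\Xi>0\}$. Fix a point of this set and vary a single vector $b_j$. A linear function that is nonnegative wherever another nonzero linear function is positive must be a multiple of it. Hence $\Theta/\Xi$ has zero derivative with respect to each $b_j$, and it is locally constant on $\{\Xi>0\}$. Since $\Theta$ and $\Xi$ are polynomials, $\theta=c\xi$ with $c>0$. This contradicts $\ip\theta\eta\le0$.
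\end{proof}

\begin{thebibliography}{99}

\bibitem{Alk} Yu.~A. Alkhutov, The Harnack inequality and the H\"older property of solutions of nonlinear elliptic equations with a nonstandard growth condition, \emph{Differ. Equ.} 33 (1997), 1653--1663.

\bibitem{AFS} K. Astala, D. Faraco, L. Sz\'ekelyhidi Jr., Convex integration and the $L^p$ theory of elliptic equations, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} (5) 7 (2008), 1--50.

\bibitem{BSS} A. Balci, S. Sil, M. Surnachev, Gradient estimates for $p(\cdot)$-harmonic differential forms, arXiv preprint, May 2026.

\bibitem{Bar} P. Baroni, Sharp H\"older estimates for $p$-Laplace type equations with measure data, arXiv:2612.06270.

\bibitem{DM} B. Dacorogna, P. Marcellini, General existence theorems for Hamilton--Jacobi equations in the scalar and vectorial cases, \emph{Acta Math.} 178 (1997), 1--37.

\bibitem{DG57} E. De Giorgi, Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari, \emph{Mem. Accad. Sci. Torino} (3) 3 (1957), 25--43.

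\bibitem{DG68} E. De Giorgi, Un esempio di estremali discontinue per un problema variazionale di tipo ellittico, \emph{Boll. Un. Mat. Ital.} (4) 1 (1968), 135--137.

\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi Jr., The Euler equations as a differential inclusion, \emph{Ann. of Math.} 170 (2009), 1417--1436.

\bibitem{GH} M. Giaquinta, M.-C. Hong, Partial regularity of minimizers of a functional involving forms and maps, \emph{NoDEA} 11 (2004), 469--490.

\bibitem{Giu} E. Giusti, \emph{Direct Methods in the Calculus of Variations}, World Scientific, 2003.

\bibitem{Ham} C. Hamburger, Regularity of differential forms minimizing degenerate elliptic functionals, \emph{J. Reine Angew. Math.} 431 (1992), 7--64.

\bibitem{ISS} T. Iwaniec, C. Scott, B. Stroffolini, Nonlinear Hodge theory on manifolds with boundary, \emph{Ann. Mat. Pura Appl.} 177 (1999), 37--115.

\bibitem{JMS} O. John, J. Mal\'y, J. Star\'a, Nowhere continuous solutions to elliptic systems, \emph{Comment. Math. Univ. Carolin.} 30 (1989), 33--43.

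\bibitem{KK02} K. Kang, S. Kim, On the H\"older continuity of solutions of a certain system related to Maxwell's equations, \emph{SIAM J. Math. Anal.} 34 (2002), 87--100.

\bibitem{KK11} K. Kang, S. Kim, Elliptic systems with measurable coefficients of the type of Lam\'e system in three dimensions, \emph{J. Differential Equations} 251 (2011), 2466--2493; arXiv:1011.3874.

\bibitem{Kec} A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{Kir} B. Kirchheim, \emph{Rigidity and Geometry of Microstructures}, Habilitation thesis, University of Leipzig, 2003.

\bibitem{MaS} A. Marino, S. Spagnolo, Un tipo di approssimazione dell'operatore $\sum D_i(a_{ij}(x)D_j)$ con operatori $\sum D_j(\beta(x)D_j)$, \emph{Ann. Scuola Norm. Sup. Pisa} (3) 23 (1969), 657--673.

\bibitem{MC} G.~W. Milton, A.~V. Cherkaev, Which elasticity tensors are realizable?, \emph{J. Eng. Mater. Technol.} 117 (1995), 483--493.

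\bibitem{MS} S. M\"uller, V. \v Sver\'ak, Convex integration for Lipschitz mappings and counterexamples to regularity, \emph{Ann. of Math.} 157 (2003), 715--742.

\bibitem{PS} L.~C. Piccinini, S. Spagnolo, On the H\"older continuity of solutions of second order elliptic equations in two variables, \emph{Ann. Scuola Norm. Sup. Pisa} (3) 26 (1972), 391--402.

\bibitem{Sou} J. Sou\v cek, Singular solutions to linear elliptic systems, \emph{Comment. Math. Univ. Carolin.} 25 (1984), 273--281.

\bibitem{Uhl} K. Uhlenbeck, Regularity for a class of non-linear elliptic systems, \emph{Acta Math.} 138 (1977), 219--240.

\bibitem{Yin} H.-M. Yin, Optimal regularity of solution to a degenerate elliptic system arising in electromagnetic fields, \emph{Commun. Pure Appl. Anal.} 1 (2002), 127--134.

\end{thebibliography}
\end{document}
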